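\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\vt}{\vartheta}
\title[Quantum traces and theta functions]{Quantum traces for $\mathrm{SL}_n(\mathbb{C})$:\\ Bracelets, theta functions, and positivity}
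\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that, for every $n$ and every triangulated punctured surface, the $\SL_n$-quantum trace of a bracelet is a quantum theta function. A bracelet is a family of disjoint essential simple closed curves, each threaded by a monomial symmetric function. It follows that the quantum trace of an essential simple multicurve, colored by arbitrary representations, has positive coefficients in every cluster chart. We also extend the bracelets to a basis of the $\SL_n$-skein algebra at generic $q$. This basis is invariant under the mapping class group, and its structure constants and quantum traces are positive. The case $n=2$ is due to Mandel and Qin.
\end{abstract}
\maketitle

\section{Introduction}

The $\SL_n(\C)$-character variety of a punctured surface $\fS$ can be quantized in two ways. Topology gives the skein algebra $\sS^q_n(\fS)$, spanned by framed oriented links in $\fS\times(0,1)$ \cite{Sik}. Cluster geometry gives a quantum torus $\sT(\lambda)$ for each ideal triangulation $\lambda$ \cite{FG06,FG09}. They are related by the quantum trace map
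\[
\Tr_\lambda:\sS^q_n(\fS)\to\sT(\lambda).
\]
Bonahon and Wong \cite{BW} constructed it for $n=2$. Douglas \cite{Dou} gave a state sum for all $n$ and proved its isotopy invariance for $n=3$. The construction was completed by Kim \cite{Kim} for $n=3$ and by L\^e and Yu \cite{LY} in general.

A main reason for wanting this map is the duality conjecture of Fock and Goncharov \cite{FG06,FG09}. It predicts a canonical basis of quantum functions, with positive Laurent expansions and positive structure constants, in which simple closed curves are represented by invariants of their monodromy. Functions with the predicted positivity now exist. They are the theta functions of Gross, Hacking, Keel and Kontsevich \cite{GHKK}, quantized by Davison and Mandel \cite{DM}; see \cite{GS} for their application to these moduli spaces. However, they are defined by counting broken lines in a scattering diagram, and their definition makes no reference to curves or monodromy.

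For a dominant weight $\mu$, let $m_\mu$ be the monomial symmetric function. Threading it along a simple closed curve $\gamma$ gives an element $m_\mu(\gamma)$ of the skein algebra, whose classical limit is $m_\mu$ evaluated on the eigenvalues of the monodromy. A \emph{bracelet} is a product of such elements over disjoint, non-parallel curves. For $\SL_n$, the expectations of Fock--Goncharov and of Thurston \cite{Thu} take the following form.

\begin{conjecture}[duality for curves]\label{conj}
Bracelets belong to the canonical basis. Moreover, they extend to a basis of the skein algebra with positive structure constants and positive quantum traces.
\end{conjecture}

We prove both statements, for all $n$. We work over $\K=\C(q^{1/2n^2})$.

\begin{theorem}[Theorem \ref{thm:main}, bracelets are theta functions]\label{thm:intro1}
Let $\fS$ be a punctured surface, possibly with boundary, with an ideal triangulation $\lambda$. The quantum trace of a bracelet, none of whose curves bounds a once-punctured disk, is a quantum theta function.
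\end{theorem}

\begin{corollary}[quantum Laurent positivity]\label{cor}
Color the curves of such a bracelet by arbitrary finite-dimensional representations of $\SL_n$. The quantum trace of the resulting colored link is a Laurent polynomial with coefficients in $\Z_{\geq0}[q^{\pm1}]$, in the chart of $\lambda$ and in every other cluster chart.
\end{corollary}

\begin{theorem}[Theorem \ref{thm:basis}, positive basis]\label{thm:intro2}
Let $\fS$ have empty boundary. Then $\sS^q_n(\fS)$ has a basis that contains all bracelets and is permuted by the mapping class group. Its structure constants lie in $\Z_{\geq0}[q^{\pm1/n}]$, and the quantum traces of its elements have coefficients in $\Z_{\geq0}[q^{\pm1}]$.
\end{theorem}

For $n=2$, Theorems \ref{thm:intro1} and \ref{thm:intro2} are due to Mandel and Qin \cite{MQ}. Earlier, Cho, Kim, Kim and Oh \cite{CKKO} proved Laurent positivity for triangulations, and Bousseau \cite{Bou} proved positivity of structure constants for two small surfaces. For $n=3$, Kim \cite{Kim} constructed a duality map of bangle type. Ishibashi and Yuasa \cite{IY} proved positivity for $\mathfrak{sl}_3$-loops in the charts of decorated triangulations, when there are no interior punctures. For general $n$, classical positivity in triangulation charts goes back to \cite{FG06}. Cheung, Magee, Mandel and Muller \cite{CMMM} proved that theta functions are compatible with gluing, and treated the loop elements coming from Kronecker subquivers. We use their valuative independence theorem.

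The proof has three steps. First, valuative independence and a rigidity property of character varieties show that the bracelets on one curve span the same space as a set of theta functions. Second, we show that the quantum eigenvalues of the monodromy are monomials in a limiting chart of the scattering diagram. This comes from the Frobenius property of quantum traces \cite{BH,KLW}, used at infinitely many roots of unity. Third, by positivity, a theta function occurring in a bracelet is a partial sum of a Weyl orbit of eigenvalue monomials. A Galois argument shows that it is the whole orbit.

The idea that eigenvalues become coordinates in an infinitely twisted chart appears in \cite{GMN}. Limits of Dehn twists are central to \cite{MQ}, and we use them in \S\ref{sec:punctures}. Schrader and Shapiro \cite{SS} diagonalize quantum monodromies by a different method. The injectivity of $\Tr_\lambda$ at generic $q$, recovered in Proposition \ref{prop:basis}, is not claimed as new; compare \cite{LY,BFR}. We do not treat closed surfaces. Nor do we compare the basis of Theorem \ref{thm:intro2} with the integral form spanned by webs.

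\section{Quantum trace polynomials of bracelets}

\subsection{Topological setup}

A \emph{punctured surface} $\fS$ is a compact connected oriented surface minus a non-empty finite set of punctures, which meets every boundary circle. As in \cite{Dou}, ideal triangulations have no self-folded triangles, and we assume that one exists. Any two are connected by flips through such triangulations \cite[\S6]{Lab}.

We call $\fS$ \emph{bordered} if it has at least two punctures and all of them lie on the boundary. A bordered surface is \emph{ample} if $\pi_1(\fS)$ has rank $s\geq1$ and each boundary circle has at least $2s+1$ punctures. A bordered surface with $s\geq1$ becomes ample after attaching triangles along its boundary.

A simple closed curve is \emph{essential} if it bounds neither a disk nor a once-punctured disk. Curves are oriented and meet the edges of $\lambda$ minimally. An essential curve $\gamma$ on a bordered surface is of one of two types.
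\begin{enumerate}[(a)]
\item Some ideal arc with distinct endpoints crosses $\gamma$ exactly once.
\item The curve $\gamma$ bounds a compact subsurface $\Sigma$ of genus $g\geq1$.
\end{enumerate}

\subsection{Weights}

Let $G=\SL_n(\C)$, with weight lattice $P$ and Weyl group $W=S_n$. Let $\varepsilon_1,\dots,\varepsilon_n$ be the weights of $\C^n$. Put $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$ and $\varpi_i=\varepsilon_1+\dots+\varepsilon_i$, so that $\varpi_0=\varpi_n=0$. The invariant form $(\varepsilon_a,\varpi_j)$ equals $1-j/n$ if $a\leq j$, and $-j/n$ otherwise. In the group ring $\Z[P]$, put
\[
m_\mu=\sum_{\nu\in W\mu}x^\nu,\qquad e_i=m_{\varpi_i}.
\]
Then $\Z[P]^W=\Z[e_1,\dots,e_{n-1}]$. We write $V_\mu$ for the irreducible representation of highest weight $\mu$.

\subsection{Quantum tori}

Let $\omega^{1/2}$ be an indeterminate, $q=\omega^{n^2}$ and $\K=\C(\omega^{1/2})$. The word \emph{classical} refers to the specialization $\omega^{1/2}=1$.

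Each triangle of $\lambda$ carries \emph{dots}. They are the triples of non-negative integers with sum $n$, other than the three corners, with one coordinate for each vertex. Dots on a common edge are identified. Let $\bar I$ be the set of all dots, and $I$ the set of those not on $\partial\fS$. Write $\delta_v$ for the standard basis vectors. Let $B(\delta_u,\delta_v)$ be the exchange matrix of the Fock--Goncharov quiver, extended bilinearly. Put
\[
L=\{\ell\in\tfrac1n\Z^I:\ B(\ell,\delta_v)\in\Z\text{ for all }v\in\bar I\},
\]
and define $\bar p(\ell)=(B(\ell,\delta_v))_{v\in\bar I}$ and $p(\ell)=(B(\ell,\delta_v))_{v\in I}$.

The quantum torus $\sT(\lambda)$ has the $\K$-basis of Weyl-ordered monomials $X^\ell$, $\ell\in L$, with
\[
X^\ell X^{\ell'}=q^{B(\ell,\ell')}X^{\ell+\ell'}.
\]
Write $\ell'\leq\ell$ if $\ell-\ell'\in\Z_{\geq0}^I$, and put $|\ell|=\sum_v\ell_v$. The completion $\widehat\sT(\lambda)$ consists of the series each of whose exponents is $\leq$ one of finitely many elements of $L$. The constant term of a series is denoted $\CT$. A series \emph{involves only} $J\subseteq I$ if all its exponents vanish outside $J$.

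\subsection{The quantum trace}\label{ssec:trace}

Let $\sS^q_n(\fS)$ be the skein algebra of closed webs over $\K$. It is spanned by links \cite{Sik}. The quantum trace is an algebra homomorphism \cite{LY}, given on links by the state sum of \cite[\S5]{Dou}. In this sum, each edge is thickened to a biangle, which contributes a Reshetikhin--Turaev invariant. Each arc in a triangle contributes the $(a,a')$ entry of the left or right matrix, where $a$ and $a'$ are its entering and exiting states.

For such an arc and a dot $v$ of its triangle, let $j(v)$ be the sum of the coordinates of $v$ at the vertices on the left of the arc. The product formulas of \cite[\S\S2--3]{Dou} give the following.
\begin{enumerate}[(M1)]
\item The left matrix is upper triangular, and the right matrix is lower triangular.
\item Every monomial in the $(a,a')$ entry has exponent $(\varepsilon_c,\varpi_{j(v)})$ at $v$, for some $c=c(v)$ between $a$ and $a'$. Here $c=a$ on the entering edge and $c=a'$ on the exiting edge.
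\item The diagonal entries are Weyl-ordered monomials. Those belonging to one corner of the triangle commute, whatever the directions of the arcs.
\end{enumerate}
For (M3), note that the left matrix is a triangular point of quantum $\SL_n$. Its diagonal entries therefore commute, and those of the reversed arc are their inverses.

By (M2), an exponent of a quantum trace is congruent modulo $\Z$, on each triangle, to $1/n$ times an integral linear function of the dot. A direct check on the quiver shows that it lies in $L$.

\begin{fact}[\cite{LY,KW}]\label{fact:flip}
If $\lambda$ and $\lambda'$ differ by a flip, the Fock--Goncharov sequence of quantum mutations takes $\Tr_\lambda$ to $\Tr_{\lambda'}$.
\end{fact}

This is a statement about the quadrilateral, transferred to $\fS$ by cutting. It applies to every flip between triangulations without self-folded triangles.

\subsection{Bracelets}

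For a simple closed curve $\gamma$ with the blackboard framing, let $e_i(\gamma)$ be $\gamma$ colored by $\Lambda^i\C^n$. It is the closure along $\gamma$ of the idempotent antisymmetrizer on $i$ strands. These elements commute. Hence $f(\gamma)$ is defined for every $f\in\Z[P]^W$. When $f$ is a character, this is $\gamma$ colored by the corresponding representation.

\begin{definition}
A \emph{bracelet} is a product $m_{\mu_1}(\gamma_1)\cdots m_{\mu_r}(\gamma_r)$. Here the $\mu_a$ are dominant weights, and the $\gamma_a$ are disjoint non-contractible simple closed curves, pairwise non-isotopic as unoriented curves. The bracelet is \emph{essential} if all the $\gamma_a$ are.
\end{definition}

\begin{fact}[\cite{KLW}; see also \cite{BH}]\label{fact:frob}
Let $\fS$ be bordered and let $N>2n$ be prime. Specialize $\omega^{1/2}$ to a primitive $N$-th root of unity. Then $\Tr_\lambda(m_{N\varpi_i}(\gamma))$ is obtained from the classical trace of $e_i(\gamma)$ by the substitution $X^\ell\mapsto X^{N\ell}$.
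\end{fact}

\subsection{Highest terms and eigenvalues}\label{ssec:highest}

Let $J(\gamma,\lambda)$ be the set of dots interior to the edges and triangles met by $\gamma$. Define a linear map $\iota=\iota_\gamma$ on $P$ by
\[
\iota(\nu)_v=\sum(\nu,\varpi_{j(v)}),
\]
where the sum is over the arcs of $\gamma$ in a triangle containing $v$. For a dot on an edge, both adjacent triangles give the same value. The vector $\iota(\alpha_i)$ lies in $\Z^I_{\geq0}$ and is non-zero.

\begin{lemma}\label{lem:top}
Let $\gamma$ be essential. The polynomial $\Tr_\lambda(e_i(\gamma))$ involves only $J(\gamma,\lambda)$. It equals $c_iX^{\iota(\varpi_i)}$ plus lower terms, where $c_i$ is a power of $\omega^{1/2}$. The map $\iota:P\to L$ is injective.
\end{lemma}

\begin{proof}
The first assertion is clear from the state sum. Each arc of $\gamma$ in a triangle is a cable of $i$ strands at consecutive heights. Insert a copy of the antisymmetrizer in the biangle at each end of each cable. Then only terms with distinct entering states and distinct exiting states survive.

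Apply (M2), using the entering states for a left turn and the exiting states for a right turn. The cable contributes at most $(\varpi_i,\varpi_{j(v)})$ at $v$, and the difference is an integer. Equality at all dots forces both sets of states to be $\{1,\dots,i\}$. By (M1), each strand then keeps its state. In that case a triangle contributes a fixed monomial times a power of $\omega^{1/2}$, by (M3). A biangle contributes the scalar by which a braid acts on a tensor product of highest weight vectors, again a power of $\omega^{1/2}$.

On a triangle, $\iota(\nu)$ has the form $\phi_1(v_1)+\phi_2(v_2)+\phi_3(v_3)$. Here
\[
\phi_t(j)=k_t(\nu,\varpi_j)+k_t'(\nu,\varpi_{n-j}),
\]
and $k_t,k_t'$ count the arcs at the $t$-th corner in the two directions. Suppose $\iota(\nu)=0$. Alternating sums over small rhombi show that each $\phi_t$ has vanishing second differences. Since $\phi_t(0)=\phi_t(n)=0$, we get $\phi_t=0$. Some corner of some triangle carries an odd number of arcs, since otherwise $\gamma$ would be two parallel copies of a multicurve. There $k_t\neq k_t'$, and $\phi_t=0$ gives $\nu=0$.
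\end{proof}

Write $\tau(f)=\tau_\gamma(f)=\Tr_\lambda(f(\gamma))$. We extend $\tau$ to non-symmetric functions. Complete $\Z[P]$ with respect to the $x^{-\alpha_j}$, and put $u_j=e_{j-1}e_{j+1}e_j^{-2}$, where $e_0=e_n=1$. Since $u_j=x^{-\alpha_j}(1+\cdots)$, each $x^{\varpi_i}/e_i$ is a power series in the $u_j$ with integer coefficients. By Lemma \ref{lem:top}, the $\tau(e_i)$ are invertible in $\widehat\sT(\lambda)$, and power series in the $\tau(u_j)$ converge. We obtain a homomorphism $\tau:\Z[P]\to\widehat\sT(\lambda)$ with
\begin{equation}\label{eq:eig}
\tau(x^\nu)=c(\nu)X^{\iota(\nu)}+\text{lower terms},
\end{equation}
where $c$ is the character of $P$ with $c(\varpi_i)=c_i$. All coefficients lie in $\Z[\omega^{\pm1/2},1/[n]_q!]$. The series $\tau(x^{\varepsilon_a})$ are the \emph{quantum eigenvalues} of $\gamma$. In particular, $\tau(m_\mu)$ has highest term $c(\mu)X^{\iota(\mu)}$.

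\subsection{Relation to Fock--Goncharov theory}\label{ssec:FG}

Let $\fS$ be bordered, with $\pi_1(\fS)$ of rank $s$. Let $U\subset G$ be a maximal unipotent subgroup. After trivializing the tangent bundle of $\fS$, the space of decorated twisted local systems is the quotient by $G$ of
\[
Y=G^s\times(G/U)^{\{\text{punctures}\}}.
\]
A point of $Y$ is a representation $\rho$ together with one decorated flag for each puncture. Even powers of Dehn twists act on $\rho$ in the usual way.

The Fock--Goncharov coordinates $A_v$, $v\in\bar I$, are algebraically independent $G$-invariant regular functions on $Y$. The function $A_v$ is a determinant formed from the flags at those vertices where $v$ has a non-zero coordinate. The map $\bar p$ is injective \cite[\S11]{LY}. So $X^\ell\mapsto A^{\bar p(\ell)}$ identifies classical Laurent polynomials with rational functions on $Y$, compatibly with flips. Under this identification, the classical limit of $\tau(f)$ is $f$ evaluated on the eigenvalues of $\pm\rho(\gamma)$ \cite{FG06}. The sign depends only on $\gamma$ and will play no role. Put
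\[
\sO=\C[G^s]^G,\qquad \sO_\gamma=\{\text{regular class functions of }\rho(\gamma)\}\subseteq\sO.
\]

\begin{fact}[\cite{IOS}]\label{fact:IOS}
Let $\fS$ be bordered. Every $G$-invariant regular function on $Y$ is a polynomial in the cluster variables, the frozen variables, and the inverses of the frozen variables.
\end{fact}

\section{Quantum theta functions}

\subsection{Broken lines}

We use the scattering diagram in $\mathbb R^I$ of the quiver on $I$, with wall functions expanded in the variables $X^{-\delta_v}$ \cite{GHKK,DM}. A wall is a rational polyhedral cone in a hyperplane $d^\perp$, where $d\in\Z^I_{\geq0}$ is primitive. Crossing it acts on $\widehat\sT(\lambda)$ by conjugation by a power series in $X^{-d}$. This fixes $X^\ell$ when $B(\ell,d)=0$, and therefore preserves $\CT$. We say that $X^{-d}$ has \emph{order} $|d|$. Up to any given order there are finitely many walls. Classically, each wall carries a power series with constant term $1$ and non-negative coefficients \cite[Theorem 1.13]{GHKK}.

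A \emph{broken line} with initial exponent $\ell$ comes in from infinity and ends at a generic point $\theta$. It has velocity $-p(\ell')$ while its exponent is $\ell'$. At a wall, its monomial may be replaced by any term of its image under wall-crossing. Classically, this multiplies it by a term of the $|B(\ell',d)|$-th power of the wall function. The sum of the final monomials is $\vt_{\ell,\theta}$. For $\theta$ in the positive orthant, it is the \emph{theta function} $\vt_\ell$. We call $\vt_\ell$ \emph{finite} if it is a Laurent polynomial.

\begin{fact}\label{fact:theta}
Theta functions have the following properties.
\begin{enumerate}[\normalfont(T1)]
\item We have $\vt_{\ell,\theta}=X^\ell+\sum_{d>0}a_dX^{\ell-d}$. The $a_d$ lie in $\Z_{\geq0}[q^{\pm1}]$, are invariant under $q\mapsto q^{-1}$, and depend on $\ell$ only through $p(\ell)$. The product of the wall-crossings from the positive orthant to $\theta$ is independent of the path, is defined over $\Z[q^{\pm1}]$, and takes $\vt_\ell$ to $\vt_{\ell,\theta}$.
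\item The product $\vt_\ell\vt_{\ell'}$ is a formal combination of the $\vt_{\ell+\ell'-d}$, $d\geq0$, with coefficients in $\Z_{\geq0}[q^{\pm1/n}]$.
\item Mutation takes the finite theta functions of a seed bijectively to those of the mutated seed.
\item Cluster monomials are theta functions. For $J\subseteq I$, keeping only the terms of $\vt_\ell$ with $d\in\Z^J$ gives the theta function of the full subquiver on $J$.
\item Let $h=\sum c_\ell\vt_\ell$ be a finite combination of finite theta functions, with all $c_\ell\neq0$. The maximum of a rational linear functional on the exponents of $h$ equals its maximum on the exponents of all these $\vt_\ell$.
\end{enumerate}
\end{fact}

Properties (T1)--(T4) are from \cite{GHKK,DM}. Property (T5) is valuative independence \cite[Theorem 1.1]{CMMM}. It holds classically, and it holds over $\K$ because quantum and classical theta functions have the same exponents, by (T1).

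Using principal coefficients, any $m\in\Z^I$ may take the place of $p(\ell)$. We write $F_m(y)=\sum a_dy^d$ for the resulting classical series in the positive orthant. Then (T2) reads
\begin{equation}\label{eq:F}
F_mF_{m'}=\sum_{d\geq0}\alpha(m,m',d)\,y^dF_{m+m'-p(d)},\qquad\alpha(m,m',d)\in\Z_{\geq0}.
\end{equation}

\subsection{Limiting monomials}

Fix $\xi\in\mathbb R^I$ with rationally independent coordinates. For a rational point $\theta$, let $\Phi_\theta$ be the product of the wall-crossings from the positive orthant to $\theta+\epsilon\xi$, in the limit $\epsilon\to0^+$. The limit exists at each order. Define
\[
E_\ell=\Phi_{p(\ell)}^{-1}(X^\ell)\in\widehat\sT(\lambda).
\]

\begin{lemma}\label{lem:E}\leavevmode
\begin{enumerate}[\normalfont(i)]
\item $\CT(\vt_{\ell'}E_\ell^{-1})$ equals $1$ if $\ell'=\ell$, and $0$ otherwise.
\item Given $k$, for all large $N$ the series $\Phi_{p(\ell)}(\vt_{N\ell})$ has no term $X^{N\ell-d}$ with $0<|d|\leq k$.
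\item Suppose that $E_{\ell_1},\dots,E_{\ell_t}$ commute pairwise, and put $\ell=\sum\ell_j$. Then $\Phi_{p(\ell)}(E_{\ell_j})=X^{\ell_j}$ for all $j$, and $E_\ell=\prod E_{\ell_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work up to order $k$. Choose an open convex cone $C$ containing $p(\ell)$ such that every wall meeting $C$ contains $p(\ell)$. A segment with exponent $N\ell$ is parallel to these walls, so it cannot begin or end with a bend in $C$.

(i) This is the standard argument of \cite[\S6]{GHKK}. The constant term in question is the coefficient of $X^\ell$ in $\vt_{\ell',\theta}$, for a point $\theta\in C$. Trace a broken line with final exponent $\ell$ backward from $\theta$. It stays in $C$, so it never bends.

(ii) For large $N$, all the vectors $p(N\ell-d)$ with $|d|\leq k$ lie in $C$. A broken line contributing such a term, traced backward, stays in $C$. Its first bend is then impossible.

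(iii) By induction it suffices to treat $t=2$. Indeed, $E_{\ell-\ell_j}$ is then the product of the other factors, and so it commutes with $E_{\ell_j}$.

Take interior points $\theta_1,\theta_2$ of the segment from $p(\ell_1)$ to $p(\ell_2)$, close enough to its ends that $\Phi_{\theta_j}(E_{\ell_j})=X^{\ell_j}$ up to order $k$. Consider the straight path from $\theta_1+\epsilon\xi$ to $\theta_2+\epsilon\xi$. A wall in $d^\perp$ crossed by this path meets the open segment and is not parallel to it. Hence $B(\ell_1,d)$ and $B(\ell_2,d)$ are both non-zero.

Suppose that some crossing is non-trivial. Choose a term $X^{-d}$ of least order in the logarithms of the conjugating series, merging the walls that are crossed at the same point. The path meets $d^\perp$ only once, so nothing cancels this term. Thus $X^{\ell_1-d}$ occurs in $\Phi_{\theta_2}(E_{\ell_1})$, as does $X^{\ell_1}$. But this series commutes with $X^{\ell_2}$, which forces $B(\ell_2,d)=0$. This is a contradiction.

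Hence $\Phi_{\theta_1}$, $\Phi_{\theta_2}$ and $\Phi_{p(\ell)/2}=\Phi_{p(\ell)}$ agree up to order $k$. This proves the first claim. The second follows because $B(\ell_1,\ell_2)=0$.
\end{proof}

\subsection{Limits of broken lines}

\begin{lemma}\label{lem:closed}
Let $J\subseteq I$, and let $m,m_N\in\Z^I$. Suppose that $m_N/r_N\to m$ for some real numbers $r_N\to\infty$. If every $F_{m_N}$ involves only $J$, then so does $F_m$.
\end{lemma}

\begin{proof}
Take a broken line contributing to $F_m$, with successive bends $y^{d_1},\dots,y^{d_t}$. The $j$-th bend is a term of $f_j^{k_j}$. Here $f_j$ is a wall function, and $k_j>0$ is the absolute value of the pairing of $m-p(d_1+\dots+d_{j-1})$ with the primitive normal of the wall.

Define $d_{j,N}=\lfloor k_{j,N}/k_j\rfloor d_j$ recursively, where $k_{j,N}$ is the corresponding pairing for $m_N-p(d_{1,N}+\dots+d_{j-1,N})$. Since $f_j$ has non-negative coefficients, $y^{d_{j,N}}$ occurs in $f_j^{k_{j,N}}$. By induction on $j$, we have $d_{j,N}/r_N\to d_j$.

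Trace a path backward from the same endpoint with these new exponents. For large $N$ it meets the same walls at nearby points, so it is a broken line for $m_N$. By positivity, $\sum_jd_{j,N}$ is an exponent of $F_{m_N}$. Hence every $d_j$ is supported on $J$.
\end{proof}

\section{Main theorems: bracelets and the positive basis}

\begin{theorem}[bracelets are theta functions]\label{thm:main}
Let $\fS$ be a punctured surface with an ideal triangulation $\lambda$, and let $n\geq2$. For every essential bracelet,
\[
\Tr_\lambda\big(m_{\mu_1}(\gamma_1)\cdots m_{\mu_r}(\gamma_r)\big)=\vt_\ell,\qquad \ell=\iota_{\gamma_1}(\mu_1)+\dots+\iota_{\gamma_r}(\mu_r).
\]
\end{theorem}

A character is a non-negative integer combination of the $m_\mu$. So Corollary \ref{cor} follows from Theorem \ref{thm:main}, (T1) and (T3).

\begin{theorem}[positive basis]\label{thm:basis}
Let $\fS$ be a punctured surface with empty boundary. There is a $\K$-basis $\sB$ of $\sS^q_n(\fS)$ with the following properties.
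\begin{enumerate}[\normalfont(A)]
\item The mapping class group permutes $\sB$.
\item The structure constants of $\sB$ lie in $\Z_{\geq0}[q^{\pm1/n}]$.
\item For every $\lambda$, the elements of $\Tr_\lambda(\sB)$ have coefficients in $\Z_{\geq0}[q^{\pm1}]$.
\item Every bracelet, essential or not, belongs to $\sB$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n=2$, the $m_\mu$ are the Chebyshev polynomials, and $\sB$ is the bracelet basis of \cite{Thu}. For $n=3$, the first theta functions on a curve are $e_1$, $e_2$, $e_1^2-2e_2$, $e_2^2-2e_1$ and $e_1e_2-3$. Curves around an interior puncture must be excluded from Theorem \ref{thm:main}. Their classical traces are sums of Poisson central monomials, each of which is a theta function.
\end{remark}

We treat ample surfaces in \S\ref{sec:basis} and \S\ref{sec:ample}, and general surfaces in \S\ref{sec:punctures}.

\section{Theta functions in the skein algebra}\label{sec:basis}

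In this section $\fS$ is ample. Choose disjoint ideal arcs $\eta_1,\dots,\eta_s$ with pairwise distinct endpoints that cut $\fS$ into a polygon. Take the generators of $\pi_1(\fS)$ dual to these arcs. Some puncture is not an endpoint of any $\eta_a$, and we triangulate the polygon by the diagonals from it. This gives a triangulation $\lambda_0$ in which every triangle has three distinct vertices.

\subsection{Closed families}

A \emph{family} $h$ is a collection of Laurent polynomials $h_\lambda\in\sT(\lambda)$, one for each triangulation, related by the mutations for the flips. An \emph{ear} is a triangle with two boundary edges. A family is \emph{closed} if, for every $\lambda$, the exponents of $h_\lambda$ vanish on all dots of all ears, including those on their third edges.

Quantum traces of links are closed families, since links can avoid ears. A finite theta function is a family, by (T3). Let $\Theta$ be the set of finite theta functions that are closed.

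\begin{lemma}\label{lem:classical}
The classical closed families are exactly the elements of $\sO$. The classical limit of $\Theta$ is a basis of $\sO$.
\end{lemma}

\begin{proof}
The ring $\sO$ is spanned by traces of links \cite{Pro}, so its elements are closed families. Conversely, let $h$ be a classical closed family. Each puncture is the tip of an ear in some triangulation. In that triangulation, $h$ is a Laurent polynomial in coordinates $A_v$ that do not use the flag at the tip. So $h$ is a rational function of $\rho$ alone. For every $\rho$, there are flags at which no coordinate $A_v$ of $\lambda_0$ vanishes. Hence $h$ is regular on $G^s$.

By \eqref{eq:F} and positivity, the finite theta functions in the variables $A_v$ span a ring. By Fact \ref{fact:IOS} and (T4), this ring contains any $h\in\sO$. The theta functions occurring in $h$ have exponents in $\bar p(L)$, by triangularity. They are closed, by (T5) applied to the functionals $\pm\ell_v$ in each triangulation. Linear independence follows from the highest terms.
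\end{proof}

\subsection{A filtration}

Put $\varpi=\varpi_{\lfloor n/2\rfloor}+\varpi_{\lceil n/2\rceil}$. It lies in the root lattice, so it defines a cocharacter $\varpi(z)$ of $G$. We have $(\varepsilon_c,\varpi)\leq1$ and $(\varpi_i,\varpi)=\min(i,n-i)$.

For an exponent $\ell$ of $\lambda_0$, put $\deg_a\ell=\ell_v+\ell_{v'}$, where $v$ and $v'$ are the dots in positions $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ on $\eta_a$. A family has \emph{degree at most $D$} if $\deg_a\ell\leq D$ for all $a$ and all its exponents. Let $\sS_D$ be the span of the links that cross each $\eta_a$ at most $D$ times. In the Peter--Weyl decomposition of $\sO$, put
\[
\sO_D=\bigoplus_{(\mu_a,\varpi)\leq D}\Big(\bigotimes_{a=1}^sV_{\mu_a}^*\otimes V_{\mu_a}\Big)^G.
\]
This space is finite-dimensional.

\begin{lemma}\label{lem:filt}\leavevmode
\begin{enumerate}[\normalfont(i)]
\item Quantum traces of elements of $\sS_D$ have degree at most $D$.
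\item Every element of $\sO_D$ is a combination of classical traces of links in $\sS_D$.
\item An element of $\sO$ of degree at most $D$ lies in $\sO_D$.
\item $\dim_\K\sS_D\leq\dim_\C\sO_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Biangle invariants preserve weights. So, by (M2), $\deg_a$ of any exponent is a sum of terms $(\varepsilon_c,\varpi)$, one for each crossing with $\eta_a$.

(ii) The representation $V_\mu$ is a summand of a tensor product of $(\mu,\varpi)$ factors, each equal to $\C^n$ or its dual. An invariant of a tensor product with equally many factors of the two kinds is a combination of contractions. Each contraction gives the trace of a link in $\sS_D$.

(iii) Consider the rescaling $X^\ell\mapsto z^{\deg_a\ell}X^\ell$. It multiplies the edge matrix of $\eta_a$ by $\varpi(z)$. Thus it replaces the holonomy $g_a$ by $g_au\varpi(z)u^{-1}$, where $u$ is a basis adapted to the flags at the two ends of $\eta_a$. These flags are independent of $\rho$ and of each other. So, if $h$ has degree at most $D$, the Laurent polynomial $h(\dots,g\varpi(z)u^{-1},\dots)$ has degree at most $D$ in $z$ for all $g,u\in G$. Therefore the span of the right translates of $h$ in the $a$-th variable has only weights $\nu$ with $(\nu,\varpi)\leq D$. This means that $h\in\sO_D$.

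(iv) Over $\K$, webs in a disk modulo the skein relations are the morphisms between the corresponding $U_q(\mathfrak{sl}_n)$-modules \cite{CKM,LS,Pou}. These modules are semisimple, with the classical multiplicities. Decompose the strands crossing each $\eta_a$ into irreducible modules. This exhibits $\sS_D$ as a subspace of a quotient of the quantum version of the direct sum defining $\sO_D$.
\end{proof}

\begin{proposition}\label{prop:basis}
For an ample surface, the quantum trace is an isomorphism from $\sS^q_n(\fS)$ onto the $\K$-span of $\Theta$.
\end{proposition}

\begin{proof}
Let $H_D$ be the $\K$-space of closed families of degree at most $D$. A finite-dimensional subspace of $H_D$ has a basis whose classical limits in the chart $\lambda_0$ exist and are linearly independent. Mutations preserve the order of vanishing at $\omega^{1/2}=1$, so these limits are classical closed families. By Lemmas \ref{lem:classical} and \ref{lem:filt}(iii), we get $\dim H_D\leq\dim\sO_D$.

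By Lemma \ref{lem:filt}(i) and (ii), the trace maps $\sS_D$ into $H_D$ with rank at least $\dim\sO_D$. By (iv), this map is bijective. Finally, the classical limit of $\Theta\cap H_D$ spans $\sO_D$, by Lemma \ref{lem:classical} and (T5). So $\Theta\cap H_D$ is a basis of $H_D$. Now let $D\to\infty$.
\end{proof}

\section{Ample surfaces: proof of the main theorem}\label{sec:ample}

We continue to assume that $\fS$ is ample. Fix $\lambda$ and an essential curve $\gamma$.

\subsection{The span of the bracelets on one curve}

\begin{lemma}\label{lem:span}
As $\mu$ runs over the dominant weights, the $\tau(m_\mu)$ and the $\vt_{\iota(\mu)}$ have the same $\K$-span.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:basis}, $\tau(m_\mu)$ is a finite combination of elements of $\Theta$. Let $\vt$ be one of them, and let $h\in\sO$ be its classical limit. By (T5), in every triangulation $\lambda'$ the polynomial $h_{\lambda'}$ involves only $J(\gamma,\lambda')$. So $h$ is determined by the restriction of the decorated local system to the triangles met by $\gamma$. We claim that $h\in\sO_\gamma$.

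Suppose that $\gamma$ has type (a). Choose $\lambda'$ so that $\gamma$ meets only two triangles, forming an annulus with two distinct vertices. Then $h$ is a function of $\rho(\gamma)$ and two flags. It does not depend on the flags, so it lies in $\sO_\gamma$.

Suppose that $\gamma$ has type (b). Choose $\lambda'$ containing an ideal arc parallel to $\gamma$. The same reasoning shows that $h$ is a function of $\rho|_\Sigma$. A Dehn twist in $\Sigma$ fixes $\tau(m_\mu)$ and permutes $\Theta$. So it permutes the finitely many theta functions occurring in $\tau(m_\mu)$, and some even power of it fixes $h$. By Lemma \ref{lem:rigid} of the appendix, $h\in\sO_\gamma$.

By Lemma \ref{lem:top} and \eqref{eq:eig}, the highest exponent of $h$ is therefore $\iota(\nu)$ for a dominant $\nu$. Thus $\vt=\vt_{\iota(\nu)}$, with $\iota(\nu)\leq\iota(\mu)$. For each $D$, the span of the $\tau(m_\mu)$ with $|\iota(\mu)|\leq D$ now lies in the span of the $\vt_{\iota(\nu)}$ with $|\iota(\nu)|\leq D$. The two spaces have the same finite dimension, so they are equal.
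\end{proof}

\subsection{The eigenvalues are limiting monomials}

\begin{proposition}\label{prop:eig}
We have $\tau(x^{\varpi_i})=c_iE_{\iota(\varpi_i)}$.
\end{proposition}

\begin{proof}
Put $\ell=\iota(\varpi_i)$ and $\Phi=\Phi_{p(\ell)}$. Write
\[
Z=c_i^{-1}\Phi\big(\tau(x^{\varpi_i})\big)=X^\ell+\sum_{d>0}a_dX^{\ell-d}.
\]
We must show that all the $a_d$ vanish. By Lemma \ref{lem:span}, $Z$ commutes with $\Phi(\vt_{N\ell})$ for every $N$. Taking $N$ large in Lemma \ref{lem:E}(ii), we find that $B(\ell,d)=0$ whenever $a_d\neq0$.

Suppose that $a_d\neq0$, with $|d|$ minimal. Let $N>|d|$ be a large prime. By \eqref{eq:eig}, $\tau(m_{N\varpi_i})$ differs from $\tau(x^{\varpi_i})^N$ only by terms $X^{N\ell-d'}$ with $|d'|\geq N$. Since $X^\ell$ commutes with all terms of $Z$, we obtain
\begin{equation}\label{eq:coef}
\text{the coefficient of }X^{N\ell-d}\text{ in }\Phi\big(\tau(m_{N\varpi_i})\big)\text{ is }Nc_i^Na_d.
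\end{equation}

Specialize $\omega^{1/2}$ to a primitive $N$-th root of unity $\zeta$. This is allowed, since $[n]_q!$ does not vanish there. We claim that $\Phi$ then preserves the series with exponents in $NL$. Indeed, $\Phi$ extends to the completed quantum torus on $\widetilde L=L\oplus\Z^I$ with the non-degenerate form
\[
\big((\ell_1,m_1),(\ell_2,m_2)\big)\mapsto B(\ell_1,\ell_2)+m_1\cdot\ell_2-m_2\cdot\ell_1.
\]
For large $N$, the center of this torus consists of the series with exponents in $N\widetilde L$. An automorphism preserves the center, which proves the claim.

By Fact \ref{fact:frob}, all exponents of $\Phi(\tau(m_{N\varpi_i}))$ lie in $NL$ at $\zeta$. For large $N$ we have $d\notin NL$, so \eqref{eq:coef} gives $a_d(\zeta)=0$. Thus the rational function $a_d$ has infinitely many zeros, a contradiction.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for ample surfaces]
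Write $\iota_a$, $\tau_a$ and $c^{(a)}$ for the data of $\gamma_a$. The curves are disjoint, so their quantum eigenvalues commute. Proposition \ref{prop:eig} and Lemma \ref{lem:E}(iii) give a single automorphism $\Phi=\Phi_\theta$ such that
\begin{equation}\label{eq:chart}
\Phi\big(\tau_a(x^\nu)\big)=c^{(a)}(\nu)X^{\iota_a(\nu)}\qquad\text{for all }a\text{ and all }\nu\in P.
\end{equation}
They also give $\Phi(E_{\iota_a(\nu)})=X^{\iota_a(\nu)}$ for dominant $\nu$.

First consider one curve, and drop the index. Recall that $\Phi$ preserves constant terms and that $\iota$ is injective. For dominant $\mu$ and $\nu$, it follows that $\CT(\tau(m_\mu)E_{\iota(\nu)}^{-1})$ equals $c(\mu)$ if $\nu=\mu$, and $0$ otherwise. By Lemmas \ref{lem:span} and \ref{lem:E}(i), we get $\tau(m_\mu)=c(\mu)\vt_{\iota(\mu)}$. In particular,
\[
\Phi(\vt_{\iota(\varpi_1)})=\sum_jc(\varepsilon_j-\varepsilon_1)X^{\iota(\varepsilon_j)}.
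\]
These coefficients are powers of $\omega^{1/2}$ and are invariant under $q\mapsto q^{-1}$, so they equal $1$. Since $\sum\varepsilon_j=0$, we conclude that $c=1$. This proves the theorem for one curve.

In general, the trace of the bracelet is $\prod_a\vt_{\iota_a(\mu_a)}$. By (T2), it is $\vt_\ell$ plus a combination of other theta functions with non-negative coefficients. All of them lie in $\Theta$, by Proposition \ref{prop:basis}. By positivity, it suffices to show that the other terms vanish classically. So set $\omega^{1/2}=1$.

For $\boldsymbol\nu\in P^r$, put $z^{\boldsymbol\nu}=\prod_a\tau_a(x^{\nu_a})$. These elements lie in a splitting field, over the fraction field of $\sO$, of the characteristic polynomials of the $\rho(\gamma_a)$. By Lemma \ref{lem:galois}, its Galois group is $W^r$.

By \eqref{eq:chart}, the kernel of $\boldsymbol\nu\mapsto\sum\iota_a(\nu_a)$ is $\{\boldsymbol\nu:z^{\boldsymbol\nu}=1\}$, which is $W^r$-stable. If it were non-zero, it would contain a non-zero multiple of a simple root of one factor. Lemma \ref{lem:top} excludes this. Hence the $\Phi(z^{\boldsymbol\nu})$ are distinct monomials.

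The trace of the bracelet is the sum of the $z^{\boldsymbol\nu}$ over the orbit $W^r(\mu_1,\dots,\mu_r)$. By (T1), $\Phi$ takes every theta function to a series with non-negative integer coefficients. Therefore $\vt_\ell$ is the sum of the $z^{\boldsymbol\nu}$ over a non-empty subset of this orbit. Since $\vt_\ell\in\sO$, the subset is stable under the Galois group. It is thus the whole orbit.
\end{proof}

\section{Interior punctures}\label{sec:punctures}

\subsection{Gluing}

We must show that gluing edges creates no new broken lines for a bracelet. Under admissibility assumptions on the surface, this follows from the gluing theorem of \cite{CMMM}, which rests on \cite{GS}. The following argument needs no such assumption.

\begin{proposition}\label{prop:glue}
Let $\fS_0$ be a bordered surface obtained by gluing some of the triangles of $\lambda$ along some of their common edges. Let $J\subseteq I$ be its set of interior dots. Let $\gamma\subset\fS_0$ be an essential curve and $\mu$ a dominant weight. Then the theta function $\vt_{\iota(\mu)}$ of $\fS$ involves only $J$.
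\end{proposition}

\begin{proof}
Let $\bar J$ be the set of all dots of $\fS_0$. The symbols $\bar p$, $A_v$ and $Y$ will refer to $\fS_0$, while $p$ and $F_m$ refer to $\fS$. Let $\varphi:\Z^{\bar J}\to\Z^I$ send $\delta_v$ to the basis vector of the image of $v$, or to $0$ if that image lies on $\partial\fS$. Then $\varphi\bar p=p$ on vectors supported on $J$.

Call $m\in\Z^{\bar J}$ \emph{good} if $F_{\varphi(m)}$ is a polynomial involving only $J$. Let $\mathscr G$ be the span of the Laurent polynomials $A^mF_{\varphi(m)}(X^{-1})$ with $m$ good. By \eqref{eq:F} and positivity, $\mathscr G$ is a ring.

\emph{Step 1: $\mathscr G$ contains the cluster variables and frozen variables of $\fS_0$.} For the initial variables this is clear. Any other cluster variable has the form $A^mF(X^{-1})$, where $F$ is its $F$-polynomial. By the separation formula \cite{FZ}, we have $m_v=\max_d\bar p(d)_v$ for $v\notin J$, where $d$ runs over the exponents of $F$.

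Apply the same mutations to the quiver of $\fS$. We get a cluster variable with the same $F$-polynomial. Its $g$-vector $m'$ agrees with $m$ on $J$, and $m'_v=\max_dp(d)_v$ for $v\in I\setminus J$. Hence $\varphi(m)-m'$ is non-negative and vanishes on $J$. So $\varphi(m)$ is the $g$-vector of a cluster monomial with $F$-polynomial $F$. By (T4), $F_{\varphi(m)}=F$.

\emph{Step 2: a test function.} Let $V=V_{n\mu}$, on which the center of $G$ acts trivially. We choose $G$-equivariant regular maps $u:Y\to V$ and $u^*:Y\to V^*$ attached to the two sides of $\gamma$.

In type (a), take the highest weight vectors given by the decorated flags at the two ends of an arc crossing $\gamma$ once. In type (b), obtain $u^*$ in this way from a flag outside $\Sigma$, and let $u$ be a covariant of $\rho|_\Sigma$. An irreducible representation of $\pi_1(\Sigma)$ has a closed orbit with central stabilizer. So a covariant can take any prescribed value there. In both cases we may therefore assume that, at a general point, $u$ and $u^*$ have non-zero components in all the extremal weight lines of $\rho(\gamma)$.

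Put $h=\langle u^*,u\rangle$. For a suitable choice of direction of the Dehn twist $T$ along $\gamma$,
\begin{equation}\label{eq:twist}
T^Nh=\langle u^*,\rho(\gamma)^Nu\rangle=\sum_\nu\tau(x^{N\nu})\,h_\nu.
\end{equation}
Here $\tau$ is classical and $\nu$ runs over the weights of $V$. The $h_\nu$ are rational functions of the $A_v$ and the eigenvalues, independent of $N$, and $h_{n\mu}\neq0$.

\emph{Step 3: passing to the limit.} By Fact \ref{fact:IOS}, there is a monomial $a$ in the frozen variables such that $ah$ is a polynomial in the cluster and frozen variables. The twist permutes the cluster variables and fixes the frozen ones. By Step 1, $aT^Nh\in\mathscr G$ for all $N$.

Choose a translation-invariant total order on $\Z^{\bar J}$ in which all the $\bar p(\delta_j)$, $j\in J$, are positive. The largest exponent $m_N$ of $aT^Nh$ is good. Taking largest exponents is a valuation on the fraction field of the completed Laurent ring. For large $N$, the term $\nu=n\mu$ dominates \eqref{eq:twist}, so $m_N-Nn\,\bar p(\iota(\mu))$ is constant. Now apply Lemma \ref{lem:closed} to the sequence $\varphi(m_N)$.
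\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Fact \ref{fact:flip} and (T3), it suffices to show that the trace is a theta function for one triangulation. Its index in any other triangulation is its highest exponent, which is given by \eqref{eq:eig}.

The curves are essential, so every interior puncture is the endpoint of an ideal arc that misses them. Take a maximal system of such arcs and complete it to a triangulation. If self-folded triangles appear, flip their enclosing loops. In the resulting triangulation $\lambda$, every interior puncture is the endpoint of an edge missed by all the curves.

Consider one of the curves, $\gamma$. Glue the triangles met by $\gamma$ along the edges crossed by $\gamma$. The result $\fS_0$ has no interior punctures. If it has only one puncture, then it has a single boundary edge. In that case either $\fS_0=\fS$, or we add to $\fS_0$ the triangle on the other side of this edge, which makes $\fS_0$ bordered.

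Let $J$ be the set of interior dots of $\fS_0$. The theta function $\vt_{\iota(\mu)}$ of $\fS$ involves only $J$, trivially if $\fS_0=\fS$, and by Proposition \ref{prop:glue} otherwise. Attach triangles to $\fS_0$ to obtain an ample surface. The polynomial $\tau(m_\mu)$ is the same on both surfaces. On the ample one it is a theta function involving only $J$. By (T4), both theta functions equal that of the subquiver on $J$. Hence $\tau(m_\mu)=\vt_{\iota(\mu)}$ on $\fS$.

For several curves, put $J=\bigcup_aJ(\gamma_a,\lambda)$. The trace of the bracelet is $\prod_a\vt_{\iota_a(\mu_a)}$, and it involves only $J$. By positivity, so does $\vt_\ell$. Cut $\fS$ along the edges missed by the curves. Join the components by triangles in the pattern of a tree, and attach further triangles to obtain an ample surface. The same comparison with the subquiver on $J$ shows that the trace equals $\vt_\ell$. \qed

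\subsection{Proof of Theorem \ref{thm:basis}}

Replace each puncture of $\fS$ by a boundary circle with $2s+1$ punctures, where $s$ is the rank of $\pi_1(\fS)$. This gives an ample surface $\fS^\circ$ with the same skein algebra. Using Proposition \ref{prop:basis}, let $\sB$ be the preimage of $\Theta$.

Every mapping class of $\fS$ lifts to $\fS^\circ$, and the lift permutes $\Theta$. This gives (A). Property (B) is (T2). Every bracelet is essential in $\fS^\circ$, so Theorem \ref{thm:main} gives (D).

For (C), start from $\lambda$. For each puncture in turn, slit an edge ending at it. Insert a triangle whose sides are the two copies $\eta',\eta''$ of that edge and a new boundary edge at the puncture. Then attach triangles along the boundary. This gives a triangulation $\lambda^\circ$ of $\fS^\circ$.

A link in good position for $\lambda$ crosses an inserted triangle only by arcs between $\eta'$ and $\eta''$. Name the two edges so that an arc from $\eta'$ to $\eta''$ turns left. By (M1) and (M2), every such arc, in either direction, contributes exponents on $\eta'$ at least as large as the corresponding exponents on $\eta''$. Equality at all dots holds exactly for the diagonal entries. By (M3), a product of diagonal entries is the Weyl-ordered monomial determined by its exponents on $\eta'$.

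It follows that $\Tr_\lambda$ is obtained from $\Tr_{\lambda^\circ}$ by keeping the monomials whose exponents agree on each pair $\eta',\eta''$, and forgetting the new dots. This operation preserves the positivity given by (T1). \qed

\appendix

\section{Two lemmas on character varieties}

The first lemma is an algebraic relative of the ergodicity theorem of Pickrell and Xia \cite{PX}. We give a direct proof.

\begin{lemma}\label{lem:rigid}
Let $\Sigma$ be a compact surface of genus $g\geq1$ with one boundary curve $\gamma$, and let $h\in\C[G^{2g}]^G$. Suppose that each Dehn twist has a non-zero power that multiplies $h$ by a scalar. Then $h$ is a regular class function of $\rho(\gamma)$.
\end{lemma}

\begin{proof}
Let $\rho$ be very general, and let $\beta$ be a non-separating simple closed curve. We can twist $\rho$ along $\beta$ by any element $z$ of the maximal torus centralizing $\rho(\beta)$. On these twists, $h$ is a Laurent polynomial in $z$. If the $k$-th power of the Dehn twist multiplies $h$ by $t$, then every character $\chi$ occurring in this polynomial satisfies $\chi(\rho(\beta))^k=t$. Since $\rho$ is very general, $\chi$ is trivial. So $h$ is constant under twisting along $\beta$.

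By Poincar\'e duality, $dh$ is a class in $H^1(\Sigma,\gamma;\mathrm{ad}\,\rho)$. Let $u$ be its image in $H^1(\Sigma;\mathrm{ad}\,\rho)$. Invariance under twisting says that $u$ restricts to zero on every such $\beta$. We claim that $u=0$.

Choose free generators $x_1,\dots,x_{2g}$, any two of which span a one-holed torus. The curves $x_i$ and $x_i^kx_j$ are simple and non-separating. So the tangent vector $u$ preserves their characteristic polynomials to first order.

A general pair $(M,M')\in G^2$ is determined up to conjugacy, with finite ambiguity, by the characteristic polynomials of $M$ and the $M^kM'$. Indeed, diagonalize $M$. The traces of the exterior powers of the $M^kM'$ then determine all principal minors of $M'$. The minors of size at most three determine $M'_{ii}$ and $M'_{ij}M'_{ji}$, and they determine each $M'_{1i}M'_{ij}M'_{j1}$ up to two choices. These quantities fix $M'$ up to diagonal conjugation.

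Hence a cocycle representing $u$ is, on $\langle x_i,x_j\rangle$, the coboundary of a unique $v_{ij}\in\mathfrak{sl}_n$. The difference $v_{ij}-v_{ik}$ lies in the Cartan subalgebra centralizing $\rho(x_i)$. Three general Cartan subalgebras are linearly independent. For an example, take the spans of the non-scalar powers of the clock matrix, of the shift matrix, and of their product. The identity
\[
(v_{ij}-v_{ik})+(v_{jk}-v_{ij})+(v_{ik}-v_{jk})=0
\]
now shows that all the $v_{ij}$ coincide. This proves the claim.

So $dh$ comes from $H^0(\gamma;\mathrm{ad}\,\rho)$. That is, it is a combination of the differentials of the $e_i(\rho(\gamma))$. Therefore $h$ is algebraic over the field $k_0=\C(e_1,\dots,e_{n-1})$.

Over a field containing $\C$, every element of $\SL_n$ is a commutator in $\SL_n$ \cite{Tho}. Apply this to the companion matrix over $k_0$. We obtain a $k_0$-algebra homomorphism from the domain $\C[G^{2g}]\otimes_{\C[e_1,\dots,e_{n-1}]}k_0$ to $k_0$. It is injective on the subfield $k_0[h]$, so $h\in k_0$. Write $h=f/f'$ with $f,f'$ coprime polynomials in the $e_i$. Every characteristic polynomial occurs for some $\rho(\gamma)$, so $f$ vanishes wherever $f'$ does. Hence $f'$ is constant.
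\end{proof}

\begin{lemma}\label{lem:galois}
Let $\gamma_1,\dots,\gamma_r$ be the curves of a bracelet on an ample surface. The characteristic polynomials of $\rho(\gamma_1),\dots,\rho(\gamma_r)$ have joint Galois group $W^r$ over $\C(G^s)$, and hence over the fraction field of $\sO$.
\end{lemma}

\begin{proof}
Let $\gamma$ be one of the curves. Every factor in $\C[G^s]$ of a non-zero element of $\sO_\gamma$ lies in $\sO_\gamma$. Indeed, such a factor is $G$-invariant, since $G$ is connected and has no non-trivial characters. In type (a), $\gamma$ is a free generator, and the factor depends only on $\rho(\gamma)$. In type (b), it depends only on $\rho|_\Sigma$. Dehn twists permute the factors up to scalars, so Lemma \ref{lem:rigid} applies.

As a class function, the discriminant is irreducible for $n\geq3$, and equals $(e_1-2)(e_1+2)$ for $n=2$. So the discriminant $\Delta_a$ of $\rho(\gamma_a)$ is square-free in $\C[G^s]$, with these same factors.

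Moreover, $\Delta_a$ and $\Delta_b$ are coprime for $a\neq b$. To see this, take the $(n-1)$-st symmetric powers of the holonomies of hyperbolic structures with geodesic boundary. On these representations, an irreducible factor of $\Delta_a$ is a non-constant function of the length of $\gamma_a$. The lengths of the curves vary independently.

Consequently, the local monodromy around a general point of $\{\Delta_a=0\}$ is a transposition in the $a$-th factor of $W^r$, and is trivial in the other factors. The Galois group also surjects onto the $a$-th factor. This follows by specializing $\rho(\gamma_a)$ to the companion matrix over $k_0$, as in the previous proof. Its intersection with the $a$-th factor is thus a normal subgroup of $W$ containing a transposition, and so is all of $W$.
\end{proof}

\begin{thebibliography}{CMMM}

\bibitem[BFR]{BFR} S. Baseilhac, M. Faitg and P. Roche, \emph{Unrestricted quantum moduli algebras, III: surfaces of arbitrary genus and skein algebras}, arXiv:2302.00396.

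\bibitem[BH]{BH} F. Bonahon and V. Higgins, \emph{Central elements in the $\mathrm{SL}_d$-skein algebra of a surface}, Math. Z. 308 (2024).

\bibitem[Bou]{Bou} P. Bousseau, \emph{Strong positivity for the skein algebras of the $4$-punctured sphere and of the $1$-punctured torus}, arXiv:2009.02266.

\bibitem[BW]{BW} F. Bonahon and H. Wong, \emph{Quantum traces for representations of surface groups in $\mathrm{SL}_2(\mathbb C)$}, Geom. Topol. 15 (2011).

\bibitem[CKKO]{CKKO} S. Y. Cho, H. Kim, H. K. Kim and D. Oh, \emph{Laurent positivity of quantized canonical bases for quantum cluster varieties from surfaces}, Comm. Math. Phys. 373 (2020).

\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer and S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).

\bibitem[CMMM]{CMMM} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

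\bibitem[DM]{DM} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021).

\bibitem[Dou]{Dou} D. C. Douglas, \emph{Quantum traces for $\mathrm{SL}_n(\mathbb C)$: the case $n=3$}, arXiv:2101.06817.

\bibitem[FG06]{FG06} V. V. Fock and A. B. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[FG09]{FG09} V. V. Fock and A. B. Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[FZ]{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras IV: coefficients}, Compos. Math. 143 (2007).

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GMN]{GMN} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. 234 (2013).

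\bibitem[GS]{GS} A. B. Goncharov and L. Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

\bibitem[IOS]{IOS} T. Ishibashi, H. Oya and L. Shen, \emph{$\mathscr A=\mathscr U$ for cluster algebras from moduli spaces of $G$-local systems}, Adv. Math. 431 (2023).

\bibitem[IY]{IY} T. Ishibashi and W. Yuasa, \emph{Skein and cluster algebras of unpunctured surfaces for $\mathfrak{sl}_3$}, arXiv:2101.00643.

\bibitem[Kim]{Kim} H. K. Kim, \emph{$\mathrm{SL}_3$-laminations as bases for $\mathrm{PGL}_3$ cluster varieties for surfaces}, arXiv:2011.14765.

\bibitem[KLW]{KLW} H. K. Kim, T. T. Q. L\^e and Z. Wang, \emph{Frobenius homomorphisms for stated $\mathrm{SL}_n$-skein modules}, arXiv:2504.08657.

\bibitem[KW]{KW} H. K. Kim and Z. Wang, \emph{Naturality of $\mathrm{SL}_n$ quantum trace maps for surfaces}, arXiv:2412.16959.

\bibitem[Lab]{Lab} D. Labardini-Fragoso, \emph{Quivers with potentials associated to triangulated surfaces, Part II: arc representations}, arXiv:0909.4100.

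\bibitem[LS]{LS} T. T. Q. L\^e and A. S. Sikora, \emph{Stated $SL(n)$-skein modules and algebras}, arXiv:2201.00045.

\bibitem[LY]{LY} T. T. Q. L\^e and T. Yu, \emph{Quantum traces for $SL_n$-skein algebras}, arXiv:2303.08082.

\bibitem[MQ]{MQ} T. Mandel and F. Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.

\bibitem[Pou]{Pou} A. Poudel, \emph{A comparison between $SL_n$ spider categories}, arXiv:2210.09289.

\bibitem[Pro]{Pro} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[PX]{PX} D. Pickrell and E. Z. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. 77 (2002).

\bibitem[Sik]{Sik} A. S. Sikora, \emph{Skein theory for $SU(n)$-quantum invariants}, Algebr. Geom. Topol. 5 (2005).

\bibitem[SS]{SS} G. Schrader and A. Shapiro, \emph{The algebraic modular functor conjecture in type $A_n$ quantum Teichm\"uller theory}, arXiv:2509.03820.

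\bibitem[Tho]{Tho} R. C. Thompson, \emph{Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. 101 (1961).

\bibitem[Thu]{Thu} D. P. Thurston, \emph{Positive basis for surface skein algebras}, Proc. Natl. Acad. Sci. USA 111 (2014).

\end{thebibliography}
\end{document}
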